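\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\D{\mathcal{D}}
\def\R{\mathcal{R}}
\def\M{\mathcal{M}}
\def\AGL{\mathrm{AGL}}
\def\PSL{\mathrm{PSL}}
\def\PGL{\mathrm{PGL}}
\def\diag{\mathrm{diag}}
\def\eps{\varepsilon}

\begin{document}

\begin{center}
{\bf\Large The Maximal Number of Automorphisms\\ of a Riemann Surface for Almost All Genera}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $N(g)$ be the largest number of automorphisms of a compact Riemann surface of genus $g\ge2$. Hurwitz (1893) proved that $N(g)\le84(g-1)$, and Larsen (2001) determined how often equality holds. Accola (1968) and Maclachlan (1969) proved that $N(g)\ge8(g+1)$, with equality for infinitely many $g$. This paper determines the behaviour of $N(g)$ for almost all $g$. The genera with $N(g)=8(g+1)$ have a natural density, and it exceeds $1/12$. For almost all $g$ one has $N(g)=(8+o(1))g$. The excess $N(g)-8(g-1)$ has a discrete limiting distribution on the even genera, while on the odd genera it equals $g^{\theta}$, where $\theta$ obeys the arcsine law.
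\end{abstract}

\section{Introduction}

A compact Riemann surface of genus $g\ge2$ has finitely many conformal automorphisms. We write $N(g)$ for the largest number that occurs in genus $g$. Surfaces with many automorphisms are closely tied to \emph{maps}, that is, to cellular embeddings of connected multigraphs. A map on an oriented surface is \emph{orientably-regular} if its orientation-preserving automorphisms are transitive on arcs. These automorphisms are conformal for a suitable complex structure, so each such map of genus $g$ gives a lower bound for $N(g)$.

The determination of $N(g)$ is one of the oldest problems on symmetries of surfaces. Hurwitz \cite{Hur} showed that $N(g)\le84(g-1)$. Macbeath \cite{Mb} showed that equality holds infinitely often, and Larsen \cite{Lar} proved that the genera for which it holds are about as frequent as the cubes. In the other direction, Accola \cite{Acc} and Maclachlan \cite{Mac} proved that
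\begin{equation}\label{AM}
N(g)\ge8(g+1)\ \text{ for all } g,\qquad N(g)\ge8(g+3)\ \text{ if } 3\mid g,
\end{equation}
and that these bounds are attained infinitely often. Further families of groups of order linear in $g$ were given by Conder and Kulkarni \cite{CK}. When $g-1$ is prime, the large groups were classified in \cite{BJ}; see also \cite{CST,IJR}. Conder, Verret and Young \cite{CVY} determined the density of the orders of the finite quotients of a fixed finitely generated group. Their result applies to one signature at a time, whereas $N(g)$ involves infinitely many signatures. To our knowledge, $N(g)$ has so far been evaluated only on sets of genera of density zero. Two questions have thus remained open: how large is $N(g)$ for a typical $g$, and how often is $8(g+1)$ its true value?

This paper answers both questions. One step resembles the reduction in the classification by Du and Zhang \cite{DZ} of the orientably-regular embeddings of complete multipartite graphs. They isolate a normal subgroup which is a product of two cyclic groups, use a one-dimensional affine quotient to control the action on it, and rebuild the map from its quotients by $2\times2$ matrices. We fix the surface instead of the graph, and obtain the following counterpart of their reduction. Density always means natural density.

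\begin{pro}[reduction theorem]\label{red}
For each integer $z\ge2$ there is a set $E_z$ of upper density $O(z^{-1/3})$ with the following property. Let $g\notin E_z$, and let $G$ be a group of $N(g)$ automorphisms of a surface of genus $g$. Then
\begin{enumerate}
\item[{\rm(1)}] $G=\langle a,b\rangle$ is the group of an orientably-regular map of valency $4$ and genus $g$, where $a$ is a vertex rotation and $b$ reverses an incident edge;
\item[{\rm(2)}] $G$ has a normal Hall subgroup $\Z_u\times\Z_v$ of index at most $z\cdot z!$, on which $a$ and $b$ act as $\diag(-1,i)$ and $\diag(-1,-1)$, where $i^2\equiv-1\pmod v$.
\end{enumerate}
\end{pro}

For odd $g$, let $\Delta(g)$ be the largest divisor of $g-1$ all of whose prime factors are congruent to $1$ modulo $4$. For even $g$, let $\Delta(g)=1$. Our main result reads as follows.

\begin{theorem}[distribution theorem]\label{main}
Define the rational number $\rho(g)$ by
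\[
N(g)=8(g-1)+16\,\rho(g)\,\Delta(g).
\]
\begin{enumerate}
\item $\rho(g)\ge1$ for every $g\ge2$.

\item For each rational $r$, the even genera with $\rho(g)=r$ have a density $\alpha_r$, and the odd genera with $\rho(g)=r$ have a density $\beta_r$. These satisfy
\[
\sum_r\alpha_r=\sum_r\beta_r=\frac12,\qquad \sum_{r>z}(\alpha_r+\beta_r)=O(z^{-1/3}),
\]
and $\alpha_r>0$ for arbitrarily large $r$.

\item The genera with $N(g)=8(g+1)$ have density $\alpha_1$, where $\frac1{12}<\alpha_1\le\frac8{27}$. The genera with $N(g)=8(g+3)$ have density $\alpha_2>\frac1{12}$. Also $\beta_1>0$.

\item For $0<\theta<1$, the genera with $N(g)-8(g-1)\le g^{\theta}$ have relative density $\frac2\pi\arcsin\sqrt\theta$ among the odd genera.

\item For fixed $\lambda>8$, the number of $g\le x$ with $N(g)\ge\lambda(g-1)$ is $O_\lambda(x/\sqrt{\log x})$, and this order of magnitude is exact if $\lambda\le16$. In particular, $N(g)/g\to8$ along a set of density one.
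\end{enumerate}
\end{theorem}

\begin{center}
\begin{tabular}{l|l|l}
\multicolumn{3}{c}{\textbf{Table 1:} Values of $N(g)$ and their densities}\\[4pt]\hline
Genera & Value of $N(g)$ & Density\\ \hline
even & $8(g+1)$ & in $(1/12,\ 8/27]$\\
even & $8(g+3)$ & greater than $1/12$\\
odd & $8(g+1)$ or $8(g+3)$ & zero\\
odd & $8(g-1)+16\Delta(g)$ & positive\\
all & at least $\lambda(g-1)$, with $\lambda>8$ & zero\\ \hline
\end{tabular}
\end{center}

\begin{rem}\rm
We add some comments on the scope of the theorem and on the sources of the proof.
\begin{enumerate}
\item For every $\delta>0$, a finite list of groups gives the exact value of $N(g)$ outside a set of upper density less than $\delta$; see Lemma~\ref{approx}. We do not determine $N(g)$ for every single $g$, and we have no closed form for $\alpha_1$.
\item Part 1 is (\ref{AM}) when $\Delta(g)=1$, and is stronger otherwise. For instance, it gives $N(35)\ge544$ instead of $288$. The cyclic coverings behind it are of a familiar kind; compare \cite{Acc,CK,Mac}. The substance of the theorem lies in the upper bounds.
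\item The congruences forced by a Sylow subgroup of prime order appear in \cite{BJ} for genus $p+1$, and a related argument is used in \cite{CVY}. Counting genera through the scarcity of orders of simple groups goes back to \cite{Lar}. This step, Lemma~\ref{sparse}, depends on the classification of the finite simple groups.
\end{enumerate}
\end{rem}

Section 2 translates the problem into group theory and collects the tools. Section 3 shows that all signatures other than $(2,4,m)$ are negligible. Section 4 treats the signatures $(2,4,m)$, for even and for odd genera separately. Section 5 assembles the proofs of Proposition~\ref{red} and Theorem~\ref{main}.

\section{Preliminaries}

All groups are finite, and we always write $h=g-1$. The order of an element $y$ is $|y|$, and $p\|k$ means that $p$ divides $k$ but $p^2$ does not. The divisor function is $\tau$ and Euler's function is $\phi$. Implied constants are absolute unless a subscript shows otherwise. Let $\D_k$ be the set of positive integers whose prime factors are all $\equiv1\pmod k$, and let $\R$ be the set of positive integers with no prime factor $\equiv1\pmod4$. Each $h\ge1$ factors uniquely as $h=D(h)R(h)$ with $D(h)\in\D_4$ and $R(h)\in\R$. Standard facts on groups can be found in \cite{Hup}.

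By the Riemann existence theorem and the Riemann--Hurwitz formula (see \cite{Bre}), a group $G$ with $|G|>8h$ acts faithfully on a surface of genus $g\ge2$ if and only if it has generators $x_1,\dots,x_s$, of orders $2\le m_1\le\dots\le m_s$, such that
\[
x_1\cdots x_s=1\quad\text{and}\quad 2h=|G|\Big(s-2-\sum_j\frac1{m_j}\Big).
\]
We call such data a \emph{large action} of \emph{signature} $(m_1,\dots,m_s)$, and we call it \emph{extremal} if $|G|=N(g)$. Always $|G|\le84h$, and by (\ref{AM}) every action of order $N(g)$ is large. The expression in brackets lies strictly between $0$ and $1/4$. Hence the signature is $(2,3,m)$, or $(2,4,m)$, or else it has all $m_j\le19$ and is of one of the forms
\[
(2,5,m),\quad(2,6,m),\quad(2,7,m),\quad(3,m_2,m_3),\quad(2,2,2,3).
\]

A \emph{quartic triple} $(G;a,b)$ is a group $G=\langle a,b\rangle$ with $|a|=4$ and $|b|=2$. We put $c=ab$, $m=|c|$ and $F=|G|/m$. The triple defines an orientably-regular map $\M(G;a,b)$ of valency $4$ with $F$ faces. Its genus, which may be $0$ or $1$, is given by
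\begin{equation}\label{RH}
|G|=8h+4F,\qquad\text{that is,}\qquad 8h=F(m-4).
\end{equation}
The large actions of signature $(2,4,m)$ correspond to the quartic triples with $h\ge1$.

We shall quote the following results.

\begin{pro}[Gorenstein and Walter \cite{GW}]\label{GW}
Let $G$ have dihedral Sylow $2$-subgroups, and let $O$ be its largest normal subgroup of odd order. Then $G/O$ is a $2$-group, or $A_7$, or lies between $\PSL(2,q)$ and $\mathrm{P\Gamma L}(2,q)$ for some odd prime power $q$.
\end{pro}

\begin{pro}\label{nt}
\begin{enumerate}
\item[{\rm(1)}] {\rm(Landau \cite{Lan})} For $k\in\{3,4,5,7\}$ and $y\ge1$, the set $\D_k$ has $O(y/\sqrt{\log2y})$ elements up to $y$. The counting functions of $\D_4$ and $\R$ are asymptotic to $c_1y/\sqrt{\log y}$ and $c_2y/\sqrt{\log y}$, where $c_1,c_2>0$.
\item[{\rm(2)}] {\rm(Brun's sieve \cite[Theorem 2.2]{HR})} If $1\le q\le\sqrt y$, then each residue class modulo $q$ contains $O\big(y/(\phi(q)\sqrt{\log2y})\big)$ elements of $\R$ up to $y$.
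\item[{\rm(3)}] {\rm(A special case of Hal\'asz's theorem \cite{Hal})} Fix $k\ge1$. A completely multiplicative function whose values are $0$ or $k$-th roots of unity has a mean value.
\end{enumerate}
\end{pro}

Splitting into the ranges $2^j\le d<2^{j+1}$ and using (1), we get for $Y\ge1$ and $J=\lfloor\log_2Y\rfloor$
\begin{equation}\label{dyadic}
\sum_{d\in\D_4,\ d\le Y}\frac1{d\sqrt{\log(2Y/d)}}\ll\sum_{j=0}^{J}\frac1{\sqrt{(j+1)(J-j+1)}}\ll1 .
\end{equation}

Call a prime $p$ \emph{solitary} for $G$ if $p\|\,|G|$ and $G$ has a chief factor of order $p$. The next two lemmas deal with the solitary primes and with the rest of $|G|$.

\begin{lem}\label{affine}
Let $p$ be solitary for $G$.
\begin{enumerate}
\item[{\rm(1)}] There is a homomorphism $\pi_p:G\to\AGL(1,p)$ whose image contains the translations and whose kernel has order prime to $p$.
\item[{\rm(2)}] Let $\chi_p:G\to\Z_p^*$ be the linear part of $\pi_p$. Suppose that $G=\langle x_1,x_2\rangle$ and that $p$ divides neither $|x_1|$ nor $|x_2|$. Then $\chi_p(x_1)\ne1$ and $\chi_p(x_2)\ne1$. Moreover, $\chi_p(x_1x_2)=1$ if and only if $p$ divides $|x_1x_2|$.
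\end{enumerate}
\end{lem}

\begin{proof}
(1) A chief factor $L/K$ of order $p$ is a normal Sylow subgroup of $G/K$, so it has a complement $X$. The centralizer of $L/K$ in $X$ is normal in $G/K$. The quotient by it is the required subgroup of $\AGL(1,p)$.

(2) None of $x_1$, $x_2$, $x_1x_2$ lies in $\ker\pi_p$. Otherwise the image would be generated by $\pi_p(x_1)$ or by $\pi_p(x_2)$, and would have order prime to $p$. A non-identity element of $\AGL(1,p)$ has linear part $1$ exactly when its order is divisible by $p$. Since $\ker\pi_p$ has order prime to $p$, the claims follow.
\end{proof}

Let $\T$ be the multiplicative monoid generated by the primes up to $19$, the squares and cubes of all primes, and the numbers $j|S|$, where $S$ is a nonabelian simple group and $j$ divides $|S|$.

\begin{lem}\label{sparse}
\begin{enumerate}
\item[{\rm(1)}] Let $w$ be a product of distinct solitary primes of $G$, including all those greater than $19$. Then $|G|/w\in\T$.
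\item[{\rm(2)}] For $z\ge1$ we have $\sum_{T\in\T,\ T>z}T^{-7/8}\ll z^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $S_1,\dots,S_l$ be the nonabelian composition factors of $G$, with multiplicity, and let $s=\prod|S_j|$. Then $s$ divides $|G|/w$. Suppose that $p>19$ divides $|G|/(ws)$ exactly once. Then $p\nmid w$, so $p$ is not solitary, and hence $p$ divides some $|S_j|$. Attach each such $p$ to one such factor $|S_j|$. What is left of $|G|/(ws)$ is a product of primes up to $19$ and of prime powers with exponent at least $2$.

(2) By the classification and the order formulas \cite{Atl}, there are $O(y^{1/3})$ nonabelian simple groups of order at most $y$; the groups $\PSL(2,q)$ give the main contribution. So for $\sigma>1/2$ the sum of $\gamma^{-\sigma}$ over the generators $\gamma$ of $\T$ converges. Therefore $\sum_{T\in\T}T^{-\sigma}\le\prod_\gamma(1-\gamma^{-\sigma})^{-1}<\infty$. Now take $\sigma=\frac78-\frac13=\frac{13}{24}$.
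\end{proof}

We shall combine (2) with the standard bound $\tau(T)^2\log(2T)/\phi(T)\ll T^{-7/8}$, which also gives $\tau(T)/T\ll T^{-7/8}$.

\section{Large actions of signature other than $(2,4,m)$}

\begin{theorem}\label{other}
Only $O(x/\sqrt{\log x})$ genera $g\le x$ carry a large action whose signature is not of the form $(2,4,m)$.
\end{theorem}

\begin{proof}
Take such an action, and let $d$ be the product of the solitary primes of $G$ which exceed $19$. We argue in two steps.

\medskip
(1) \emph{The number $d$ is prime to every $m_j$ and lies in $\D_k$, where $k\in\{3,5,7\}$ depends only on the signature.}

Let $p\mid d$, write $\chi=\chi_p$, and apply Lemma~\ref{affine}.

For the signature $(2,3,m)$, the values $\chi(x_1)$ and $\chi(x_2)$ have orders $2$ and $3$. Hence $p\equiv1\pmod3$. Also $\chi(x_1x_2)\ne1$, so $p\nmid m$.

In the other cases $p$ divides no $m_j$, because $m_j\le19$. For $(3,m_2,m_3)$, the value $\chi(x_1)$ has order $3$, so $p\equiv1\pmod3$. For $(2,m_2,m_3)$ we have $\chi(x_1)=-1$, $\chi(x_2)\ne1$ and $\chi(x_1x_2)\ne1$. So the order of $\chi(x_2)$ divides $m_2$ and exceeds $2$. For $m_2=5,6,7$ this gives $p\equiv1$ modulo $5,3,7$, respectively.

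For $(2,2,2,3)$, the group $G$ is generated by involutions, so $\chi$ takes only the values $\pm1$. Then $\pi_p(x_4)$ is a translation of order dividing $3$, hence trivial. The image of $\pi_p$ is now generated by three elements of order at most $2$ with product $1$. It has order at most $4$, which is impossible. Thus $d=1$ in this case.

\medskip
(2) \emph{Counting the genera.}

By Lemma~\ref{sparse}, $|G|=Td$ with $T\in\T$. By (1), every $m_j$ divides $T$, so there are $O(\tau(T))$ signatures for a given $T$. The genus is determined by $T$, the signature and $d$, and $d\le84x/T$. Proposition~\ref{nt}(1) and Lemma~\ref{sparse} bound the number of genera by a constant times
\begin{equation}\label{count}
\sum_{T\in\T,\ T\le\sqrt x}\frac{\tau(T)\,x}{T\sqrt{\log x}}+\sum_{T\in\T,\ T>\sqrt x}\frac{\tau(T)\,x}{T}\ll\frac{x}{\sqrt{\log x}} .
\end{equation}
\end{proof}

\section{Large actions of signature $(2,4,m)$}

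Let $(G;a,b)$ be a quartic triple. We say that it \emph{admits} $\eps$, or $\eta$, if the corresponding assignment
\[
\eps:\ a\mapsto-1,\ b\mapsto-1;\qquad\qquad \eta:\ a\mapsto i,\ b\mapsto-1
\]
extends to a homomorphism $G\to\mathbb{C}^*$. If it admits $\eps$, then $c\in\ker\eps$, so $F$ is even. If it admits $\eta$, then $\eta(c)=-i$, so $4\mid m$.

Let $n$ be the product of the solitary primes of $G$ which divide $m$, let $d$ be the product of the other solitary primes, and put $T=|G|/(dn)$. Then $T\in\T$ by Lemma~\ref{sparse}, and $m/n$ divides $T$. With $F_0=Tn/m$, formula (\ref{RH}) gives
\begin{equation}\label{basic}
F=dF_0,\qquad F_0\mid T,\qquad 8h=d\,(Tn-4F_0).
\end{equation}

\begin{lem}\label{structure}
\begin{enumerate}
\item[{\rm(1)}] We have $d\in\D_4$ and $d\mid h$. The triple admits $\eps$ if $n>1$, and it admits $\eta$ if $d>1$.
\item[{\rm(2)}] Let $u$ and $v$ be the products of the primes greater than $T$ which divide $n$ and $d$, respectively. Then $G$ has a normal Hall subgroup $H\cong\Z_u\times\Z_v$ of index at most $T\cdot T!$. On it, $a$ and $b$ act as $\diag(-1,i)$ and $\diag(-1,-1)$, where $i^2\equiv-1\pmod v$. The quotient $(G/H;aH,bH)$ is a quartic triple with $F/v$ faces, and it admits $\eps$ or $\eta$ whenever $(G;a,b)$ does.
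\item[{\rm(3)}] If the triple admits both $\eps$ and $\eta$, then $h$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A solitary prime $p$ is odd, since $4$ divides $|G|$. By Lemma~\ref{affine}, $\chi_p(b)=-1$ and $\chi_p(a)$ has order $2$ or $4$. The order is $2$ exactly when $p\mid m$. So $\chi_p$ yields $\eps$ if $p\mid n$. If $p\mid d$, then $p\equiv1\pmod4$ and $\chi_p$ yields $\eta$. Finally, $d\mid h$ by (\ref{basic}).

(2) Let $p\mid uv$, let $P$ be a Sylow $p$-subgroup, and put $K=\ker\pi_p$. Then $KP\unlhd G$. Since $G/G'$ is a $2$-group, $P\le G'$, so $P$ centralizes every chief factor of prime order. The order of any other chief factor has no solitary prime divisor, so it divides $T$. As $p>T$, the group $P$ acts trivially on these factors too. Thus $P$ stabilizes a normal series of the $p'$-group $K$, and by coprime action it centralizes $K$. Hence $KP=K\times P$ and $P\unlhd G$.

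Let $H$ be the product of these subgroups $P$. The action on $P$ is given by $\chi_p$, which was found in (1). The index of $H$ is $T$ times a product of distinct primes not exceeding $T$. The last assertions hold because $|H|$ is odd and $cH$ has order $m/u$.

(3) Here $F$ is even, $4\mid m$, and $h=\frac F2\big(\frac m4-1\big)$. Suppose that $h$ is odd. Then $F/2$ is odd and $8\mid m$. So $\langle c\rangle$ has odd index in $\ker\eps$. Hence $\ker\eps$ has cyclic Sylow $2$-subgroups, and therefore a normal $2$-complement $O$, which is normal in $G$.

We work in $G/O$, on which $\eta$ is still defined. There $\langle c\rangle$ has index $2$ and order divisible by $8$. Write $bcb=c^r$. Applying $\eta$ gives $r\equiv1\pmod4$. Now $1=a^4=(cb)^4=c^{2+2r}$, whereas $2+2r\equiv4\pmod8$. This is a contradiction.
\end{proof}

\begin{lem}\label{smalln}
For fixed $B$, only $O_B(x/\sqrt{\log x})$ genera $g\le x$ carry a quartic triple with $n\le B$.
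\end{lem}

\begin{proof}
By (\ref{basic}), the genus is determined by $n$, by $T\in\T$, by a divisor $F_0$ of $T$, and by $d\in\D_4$. For $g\ge2$ we have $d\le84x/T$. So the estimate (\ref{count}) applies for each $n\le B$.
\end{proof}

The next lemma reverses the reduction in Lemma~\ref{structure}(2).

\begin{lem}\label{lift}
Let $(G;a,b)$ be a quartic triple with $F$ faces which admits $\eps$. Let $u\ge1$ be prime to $m$, and let $v\in\D_4$ be prime to $|ba^2|$. If $v>1$, suppose also that the triple admits $\eta$. Then there is a quartic triple of order $|G|uv$, with $Fv$ faces, which has $(G;a,b)$ as a quotient.
\end{lem}

\begin{proof}
Identify $i$ with a square root of $-1$ modulo $v$. Let $y\in G$ act on $H=\Z_u\times\Z_v$ as $\diag(\eps(y),\eta(y))$, ignoring the second coordinate if $v=1$. In $H\rtimes G$ put $\tilde b=wb$, where $w=(1,1)\in H$. Since $b$ inverts $H$, the element $\tilde b$ is an involution.

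We have $a\tilde b=(-1,i)\,c$, and $c$ acts as $\diag(1,-i)$. If $v>1$, then $4\mid m$, so $\sum_{j=0}^{m-1}(-i)^j=0$. Therefore $(a\tilde b)^m=(-m,0)$. This element generates $\Z_u$, and so $|a\tilde b|=mu$.

The element $ba^2$ centralizes $\Z_v$. So for $l=|ba^2|$, the power $(\tilde ba^2)^l$ lies in $H$ and has second coordinate $l$, a unit modulo $v$. Hence $\langle a,\tilde b\rangle$ contains $H$, and equals $H\rtimes G$. The number of faces is $|G|uv/(mu)=Fv$.
\end{proof}

\begin{theorem}\label{lower}
For every $g\ge2$ we have $N(g)\ge8h+16\Delta(g)$. Hence an extremal quartic triple has $F=4\rho(g)\Delta(g)\ge4\Delta(g)$.
\end{theorem}

\begin{proof}
The Accola--Maclachlan group of order $8k$ is
\[
A(k)=(\langle c\rangle\times\langle t\rangle)\rtimes\langle b\rangle\cong(\Z_{2k}\times\Z_2)\rtimes\Z_2,\qquad bcb=c^{-1}t,\quad btb=t .
\]
Put $a=cb$, so that $a^2=t$ and $|ba^2|=2$. Then $(A(k);a,b)$ is a quartic triple with four faces which admits $\eps$. For even $g$, take $k=g+1$.

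If $k$ is even, the triple also admits $\eta$, given by $c\mapsto-i$, $t\mapsto-1$, $b\mapsto-1$. For odd $g$ the number $k=R(h)+2$ is even, and we apply Lemma~\ref{lift} with $u=1$ and $v=D(h)$. The resulting triple has order $8h+16D(h)$ and $4D(h)$ faces, so its genus is $g$. The last assertion follows from (\ref{RH}).
\end{proof}

Fix an integer $z\ge2$ and put $Z=z\cdot z!$. Let $E_z$ be the set of genera which have an extremal action that is \emph{not} a quartic triple with $n>1$ and $T\le z$.

A \emph{seed} is a quartic triple of order at most $Z$ which admits $\eps$. Up to isomorphism there are finitely many seeds. Consider a seed with group $G_1$ and $F_1$ faces. A pair $(u,v)$ of positive integers is \emph{admissible} for it if $uv$ is prime to $|G_1|$, $v\in\D_4$, and either $v=1$ or the seed admits $\eta$. Let $\rho_z(g)$ be the maximum of $1$ and of the numbers $F_1v/(4\Delta(g))$, taken over all seeds and admissible pairs with
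\begin{equation}\label{seed}
8h=v\,(|G_1|u-4F_1).
\end{equation}

\begin{lem}\label{approx}
If $g\notin E_z$, then $\rho(g)=\rho_z(g)\le z$.
\end{lem}

\begin{proof}
By Lemma~\ref{lift}, each solution of (\ref{seed}) gives a quartic triple of genus $g$ with $F_1v$ faces. Together with Theorem~\ref{lower}, this shows that $\rho_z(g)\le\rho(g)$. Lemma~\ref{structure}(2), applied to an extremal triple, gives a solution with $F_1v=F$, so equality holds. By parts (1) and (3) of that lemma, $d\le\Delta(g)$. Hence $\rho(g)\le F_0/4\le z$.
\end{proof}

It remains to bound $E_z$ and to study $\rho_z$. The arguments depend on the parity of $g$.

\subsection{$g$ is even}

\begin{theorem}\label{even}
The even elements of $E_z$ have upper density $O(z^{-1/3})$. On the even genera, $\rho_z$ takes finitely many values, each on a set which has a density.
\end{theorem}

\begin{proof}
By Theorem~\ref{other} and Lemma~\ref{smalln}, it is enough to count the even $g\le x$ which carry a quartic triple with $n>1$ and $T>z$. Since $h$ is odd, Lemma~\ref{structure} gives $d=1$. So $g$ is determined by $T$, by $F_0\mid T$ and by $n\le84x/T$. The count is at most
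\[
84x\sum_{T\in\T,\ T>z}\frac{\tau(T)}T\ll xz^{-1/3}.
\]

In (\ref{seed}) we must have $v=1$. Otherwise the lifted triple would admit both $\eps$ and $\eta$, with $h$ odd. So a seed contributes exactly when $(8h+4F_1)/|G_1|$ is an integer prime to $|G_1|$, and it then contributes $F_1/4$. Hence $\rho_z$ is periodic on the even genera.
\end{proof}

\begin{theorem}\label{explicit}
The genera $g\equiv2\pmod6$ with $N(g)=8(g+1)$ have lower density greater than $1/12$. So do the genera $g\equiv0\pmod6$ with $N(g)=8(g+3)$.
\end{theorem}

\begin{proof}
Fix one of the classes $h\equiv\pm1\pmod6$, and measure densities relative to it. We keep only the squarefree $h$. They have relative density $\prod_{p\ge5}(1-p^{-2})=9/\pi^2>0.911$.

After discarding a set of density zero, we have for each remaining $h$ an extremal quartic triple with $n>1$. It admits $\eps$, and $d=1$. Put $K=\ker\eps$. Since $F$ is even and $8h=F(m-4)$, we may write
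\[
F=2^jf,\qquad j\in\{1,2,3\},\qquad f\mid h,\qquad 2^{3-j}h=f(m-4).
\]
We proceed in three steps.

\medskip
(1) \emph{The $h$ for which $G$ is insoluble have relative upper density less than $0.112$.}

If $K$ has cyclic Sylow $2$-subgroups, then it has a normal $2$-complement, and $G$ is soluble by the odd order theorem. So they are not cyclic. In particular $j\ne1$, as $|K:\langle c\rangle|=F/2$. If $j=2$ then $m\equiv2\pmod4$, and if $j=3$ then $m$ is odd. In both cases a Sylow $2$-subgroup $S$ of $G$ has order $8$, and $S\cap K\cong\Z_2^2$. The set $S\setminus K$ contains conjugates of $a$ and of $b$, so $S$ is dihedral.

Apply Proposition~\ref{GW}. The group $G/O$ is insoluble and has the subgroup $K/O$ of index $2$. So it lies between $\PSL(2,q)$ and $\mathrm{P\Gamma L}(2,q)$ with $q\ge5$, and $\PSL(2,q)\le K/O$. Thus $8$ does not divide $|\PSL(2,q)|$, which means that $q\equiv\pm3\pmod8$. In particular $q$ is not a square. As $G/G'$ is a $2$-group, it follows that $G/O=\PGL(2,q)$ and $K/O=\PSL(2,q)$.

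Let $m_0$ be the order of $cO\in\PSL(2,q)$. Then $q(q^2-1)/m_0$ divides $F$. Since $3\nmid F$, we have $3\mid m_0$. Also $m_0\ne3$, because the $(2,3,4)$ triangle group is soluble. So $m_0$ is composite. By the list of element orders of $\PSL(2,q)$, it divides $(q+\kappa)/2$, where $\kappa=\pm1$ is determined by $3\mid q+\kappa$. As $m_0\ge6$, we get $q\ge11$.

Let $t_q$ be the odd part of $q-\kappa$. Then $t_q\ge(q-1)/4$, and $qt_q$ divides $f$, hence $h$. Since $h$ is squarefree, $q$ is prime. So $q$ is $11$, $13$ or $19$, or has the form $29+8l$ or $43+8l$ with $l\ge0$. On these two progressions we use $\frac4{q(q-1)}<\frac12\big(\frac1{q-8}-\frac1q\big)$. The relative upper density is therefore at most
\[
\sum_q\frac1{qt_q}\le\frac4{110}+\frac4{156}+\frac4{342}+\frac1{42}+\frac1{70}<0.112 .
\]

\medskip
(2) \emph{The $h$ for which $G$ is soluble and $f>1$ have relative upper density less than $0.283$.}

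Let $p\mid f$. If $p\nmid m$, then $p\|\,|G|$, so $p$ is solitary and divides $d$. This contradicts $d=1$. Hence $f\mid m$, and $2^{3-j}h\equiv-4f\pmod{f^2}$. For given $j$ and $f$, this confines $h$ to a set of relative density $f^{-2}$.

Moreover, $m$ is a multiple of $f$ with $fm\le84h$. So each pair $(j,f)$ accounts for at most $84x/f^2$ values $h\le x$, and we may sum the densities over all pairs. As $f$ is squarefree and prime to $6$, the total is at most
\[
3\Big(\prod_{p\ge5}(1+p^{-2})-1\Big)=3\Big(\frac{54}{5\pi^2}-1\Big)<0.283 .
\]

\medskip
(3) \emph{The remaining genera.}

These have relative lower density at least $0.911-0.112-0.283>1/2$. For them $f=1$, so $F$ is $4$ or $8$, and $N(g)$ is $8(g+1)$ or $8(g+3)$. If $h\equiv-1\pmod6$, then $3\mid g$, and (\ref{AM}) gives the second value.

Let $h\equiv1\pmod6$, and suppose that $F=8$. Then $m=h+4$ is prime to $6$, and $|K|=4m$. By Burnside's transfer theorem, $K$ has a normal $2$-complement. It is normal of index $8$ in $G$ and contains $c$. But then the quotient is generated by the image of $b$, which is impossible. Hence $F=4$.
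\end{proof}

\begin{lem}\label{large}
Let $k\ge3$ be odd, and let $u\ge1$ be prime to $2k$. Then $g=1+k(ku-2)$ is even and $\rho(g)\ge k$.
\end{lem}

\begin{proof}
Consider the affine transformations $a:(s,t)\mapsto(-t,s)$ and $b:(s,t)\mapsto(1-s,t)$ of $\Z_k^2$, composed from right to left. Then $(ab)^2$ is the translation by $(-1,1)$. Together with its conjugate under $a$, it generates all translations. The linear parts form a dihedral group of order $8$. So we have a quartic triple of order $8k^2$, with $m=2k$ and $F=4k$, which admits $\eps$. Lemma~\ref{lift}, with $v=1$, gives a triple with $4k$ faces and $8h=8k^2u-16k$.
\end{proof}

\subsection{$g$ is odd}

In this subsection we write $D=D(h)=\Delta(g)$ and $R=R(h)$. For an extremal quartic triple we have $d\mid D$, and we put $e=D/d$. Then (\ref{basic}) and the inequality $F\ge4D$ give
\begin{equation}\label{e}
8eR=Tn-4F_0,\qquad 4e\le F_0\le T .
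\end{equation}
Thus an extremal group uses all of $D$ apart from a factor smaller than $T$. This is what makes the following count converge.

\begin{theorem}\label{odd}
The odd elements of $E_z$ have upper density $O(z^{-1/3})$. On the odd genera, $\rho_z$ takes finitely many values, each on a set which has a density.
\end{theorem}

\begin{proof}
We treat the two assertions in turn.

\medskip
(1) \emph{The bound for $E_z$.}

By Theorem~\ref{other} and Lemma~\ref{smalln}, it is enough to count the odd $g\le x$ which have an extremal quartic triple with $T>z$. Put $L=(\log x)^6$. The genus is determined by $T$, $F_0$, $d$ and $n$, and $dn\le84x/T$. So the triples with $T>L$ account for
\[
\ll x\log x\sum_{T\in\T,\ T>L}\frac{\tau(T)}T\ll\frac x{\log x}
\]
genera. By Proposition~\ref{nt}(1), the number of $h\le x$ with $R\le L^2$ is $O(x\log\log x/\sqrt{\log x})$. We may therefore assume that $z<T\le L$ and $R>L^2$.

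Fix $T$, $F_0$, $e$ and $d$. By (\ref{e}), $R$ lies in a single residue class modulo $q=T/\gcd(T,8e)$. Also $q^2\le L^2<R\le x/(de)$. By Proposition~\ref{nt}(2), the number of possible $R$ is
\[
\ll\frac{x}{de\,\phi(q)\sqrt{\log(2x/de)}} .
\]
Summing over $d\in\D_4$ by means of (\ref{dyadic}), with $Y=x/e$, we obtain $O(x/(e\phi(q)))$.

Since $q\mid T$, we have $1/\phi(q)\le8\gcd(T,e)/\phi(T)$. Moreover $\sum_{e\le T}\gcd(T,e)/e\ll\tau(T)\log(2T)$. Summing over $e\le T$, over $F_0\mid T$ and over $T$, we get
\[
\ll x\sum_{T\in\T,\ T>z}\frac{\tau(T)^2\log(2T)}{\phi(T)}\ll xz^{-1/3}.
\]

\medskip
(2) \emph{The values of $\rho_z$.}

In (\ref{seed}), $v$ divides $D$. Write $v=D/e$. The value contributed is $F_1/(4e)$, so only the values $e\le F_1/4$ matter. Hence $\rho_z$ takes finitely many values.

The $h$ with $D\le Z$ have density zero, by Proposition~\ref{nt}(1), and we discard them. Then $v>1$, so only seeds admitting $\eta$ occur. Such a seed contributes with a given $e$ exactly when
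\[
e\mid D,\qquad \gcd(D/e,|G_1|)=1,\qquad \frac{8eR+4F_1}{|G_1|}\ \text{ is an integer prime to } |G_1| .
\]
Let $Q=(Z!)^2$. Write $h=h_0h_1$, where every prime factor of $h_0$ divides $Q$ and $h_1$ is prime to $Q$. The three conditions, and the parity of $h$, depend only on $h_0$ and on the class of $R(h_1)$ in $\Z_Q^*$.

Fix such a class. The indicator function of the corresponding integers $h_1$ is a linear combination of the functions $l\mapsto\psi_0(l)\psi(R(l))$, where $\psi$ runs over the Dirichlet characters modulo $Q$ and $\psi_0$ is the principal one. These functions have mean values by Proposition~\ref{nt}(3). So the $h$ with a given $h_0$ and a given class have a density. At most $x/h_0$ integers $h\le x$ have a given $h_0$, and $\sum1/h_0$ converges. Hence every union of these sets has a density.
\end{proof}

\begin{theorem}\label{oddsharp}
The odd genera with $\rho(g)=1$ have positive lower density.
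\end{theorem}

\begin{proof}
Consider the $h\equiv2\pmod4$ which have $D>1$ and no odd prime factor up to $z$. Their density is $\frac14\prod_{3\le p\le z}(1-1/p)\gg1/\log z$. By Theorem~\ref{odd}, if $z$ is large, those with $g\notin E_z$ have positive lower density.

Take an extremal triple for such a $g$. By (\ref{e}), $e$ is an odd divisor of $h$ with $e\le z$, so $e=1$. Then $d=D>1$. Hence the triple admits $\eta$, and $4\mid m$. Now $2h=F(m/4-1)$ shows that $F_0$ divides $2h$. As $F_0\le z$, it follows that $F_0\mid4$. So $F\le4D$ and $\rho(g)=1$.
\end{proof}

The last lemma is an arcsine law of a classical type; compare \cite{DDT}.

\begin{lem}\label{arcsine}
For $0<\theta<1$, the number of $h\le x$ with $D(h)\le x^\theta$ is $\big(\frac2\pi\arcsin\sqrt\theta+o(1)\big)x$.
\end{lem}

\begin{proof}
Let $0<s<t<1$. By Proposition~\ref{nt}(1) and partial summation, the number of $h\le x$ with $x^s<D(h)\le x^t$ is asymptotic to
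\[
\sum_{D\in\D_4,\ x^s<D\le x^t}\frac{c_2\,x}{D\sqrt{\log(x/D)}}\sim c_1c_2\,x\int_s^t\frac{d\xi}{\sqrt{\xi(1-\xi)}} .
\]
The corresponding parts of the sum (\ref{dyadic}) show that the ranges $D(h)\le x^s$ and $D(h)>x^t$ contain $O\big((\sqrt s+\sqrt{1-t})\,x\big)+o(x)$ integers. Letting $s\to0$ and $t\to1$ gives $\pi c_1c_2=1$. Taking $t=\theta$ and letting $s\to0$ gives the lemma.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Theorems~\ref{even} and \ref{odd}, the set $E_z$ has upper density $O(z^{-1/3})$. Together with Lemma~\ref{structure}(2), this proves Proposition~\ref{red}. Part 1 of Theorem~\ref{main} is Theorem~\ref{lower}.

For part 2, fix a parity and a rational $r$. By Lemma~\ref{approx}, the sets defined by $\rho(g)=r$ and by $\rho_z(g)=r$ differ only inside $E_z$. The second set has a density, by Theorems~\ref{even} and \ref{odd}. Letting $z\to\infty$, we see that the first has one too. Outside $E_z$, the function $\rho$ takes finitely many values, none larger than $z$. This gives both the two sums and the tail estimate. By Lemma~\ref{large}, for each odd $k\ge3$ the even genera with $\rho(g)\ge k$ have positive lower density. Since $\sum_r\alpha_r=1/2$, some $r\ge k$ has $\alpha_r>0$.

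For part 3, an odd genus with $N(g)\le8(g+3)$ has $\Delta(g)=1$, by part 1. Such genera have density zero. So the two densities in question are $\alpha_1$ and $\alpha_2$, and both exceed $1/12$ by Theorem~\ref{explicit}. We have $\rho(g)>1$ for $g\equiv0\pmod6$, by (\ref{AM}), and for $g=9u-5$ with $u$ prime to $6$, by Lemma~\ref{large}. These are disjoint sets of even genera, so $\alpha_1\le\frac12-\frac16-\frac1{27}=\frac8{27}$. Theorem~\ref{oddsharp} gives $\beta_1>0$.

For part 4, parts 1 and 2 show that all but $o(x)$ odd genera $g\le x$ satisfy $1\le\rho(g)\le\log x$ and $g>x/\log x$. For these,
\[
\frac{\log\big(N(g)-8h\big)}{\log g}=\frac{\log D(h/2)}{\log x}+o(1),
\]
and the claim follows from Lemma~\ref{arcsine}, applied to the integers $h/2$.

For part 5, Theorem~\ref{other} allows us to consider only quartic triples. If $|G|\ge\lambda h$, then $8m/(m-4)\ge\lambda$, so $n\le m\le4\lambda/(\lambda-8)$. Lemma~\ref{smalln} now gives the upper bound. If $h=2D$ with $D\in\D_4$, then $N(g)\ge16h$ by part 1, and there are $\gg x/\sqrt{\log x}$ such genera up to $x$. Finally, letting $\lambda$ decrease to $8$ slowly enough, we obtain a set of density one along which $N(g)/g\to8$. \qed

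\end{document}
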